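\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{claim*}{Claim}
\newtheorem*{question*}{Question}

\newcommand{\CM}{\mathcal M}
\newcommand{\MM}{\mathbb M}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\shcl}{shcl}
\DeclareMathOperator{\tp}{tp}

\title{O-minimal structures without fields are semilinear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if an o-minimal structure defines no infinite field, then each of its
definable sets is a Boolean combination of inequalities
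$f_1(x_1)+\cdots+f_n(x_n)>0$, where the $f_i$ take values in an ordered vector
space. The structure is not assumed to expand a group. We deduce that almost linear
bounds in Zarankiewicz's problem hold in exactly those o-minimal structures which
define no infinite field, and that the three cases of the Trichotomy Theorem are
distinguished by the growth of Ramsey functions.
\end{abstract}

\maketitle

\section{Introduction}

The Trichotomy Theorem of Peterzil and Starchenko, \cite{PS}, describes an o-minimal
structure near each of its points. The structure there is trivial, or is that of an
ordered vector space, or expands a real closed field. The theorem does not say how
these local pictures fit together.

Two global results are known in the absence of fields. If all points are trivial,
then every definable set is a Boolean combination of binary relations, by Mekler,
Rubin and Steinhorn, \cite{MRS}. If the structure expands an ordered group, or an
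interval in one, then it is elementarily equivalent to a reduct of an ordered vector
space, or of an interval in one, by Loveys and Peterzil, \cite{LP}. In general,
however, a structure may contain unboundedly many group-intervals. These move in
definable families, and a definable map may link a small part of one of them to a
small part of another, far away.

This gap matters in combinatorics. Basit, Chernikov, Starchenko, Tao and Tran,
\cite{BCSTT}, proved an almost linear bound in Zarankiewicz's problem for
hypergraphs defined by linear inequalities. Using \cite{LP}, they extended it to
o-minimal \emph{expansions of groups} which define no field. For arbitrary o-minimal
structures without fields they obtained a bound under a much stronger hypothesis:
the whole definable relation, and not only the finite hypergraph being counted, must
omit a complete hypergraph. (See \cite{EPa} for more on that version of the
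problem.) This leaves:

\begin{question*}
Does the almost linear bound hold in every o-minimal structure which defines no
infinite field?
\end{question*}

We answer the question positively, by means of a global description of the definable
sets. All o-minimal structures in this paper are densely ordered.

\begin{defn}
A \emph{separated inequality} on $M^n$ is a condition
$$f_1(x_1)+\cdots+f_n(x_n)>0,$$
where $f_1,\ldots,f_n$ are arbitrary functions from $M$ into an ordered
$\QQ$-vector space. A subset of $M^n$ is \emph{semilinear} if it is given by a finite
Boolean combination of separated inequalities.
\end{defn}

\begin{bigtheorem}\label{main}
If an o-minimal structure $\CM$ defines no infinite field, then every definable
subset of $M^n$ is semilinear.
\end{bigtheorem}

The functions $f_i$ are not required to be definable, and there may be no definable
group for them to map into. In the language of Walsberg, \cite{Wa}, the theorem says
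that $\CM$ is locally trace definable in a divisible ordered abelian group. As far
as we know, this was previously available only in the two cases described above.

\subsection{Two combinatorial consequences}

Let $E\sub M^{d_1}\times\cdots\times M^{d_r}$. A \emph{finite part of $E$ of size
$n$} is a set $E\cap (X_1\times\cdots\times X_r)$ with $|X_1|+\cdots+|X_r|=n$. It is
\emph{$k$-free} if it contains no product of $r$ sets of size $k$.

\begin{bigtheorem}\label{zar}
The following are equivalent for an o-minimal structure $\CM$.
\begin{enumerate}
\item $\CM$ defines no infinite field.
\item Every definable set is semilinear.
\item For every $r\geq 2$, every definable $r$-partite relation $E$, every $k$ and
every $\varepsilon>0$, the $k$-free finite parts of $E$ of size $n$ have
$O_{E,k,\varepsilon}(n^{r-1+\varepsilon})$ elements.
\item For every definable bipartite relation $E$, the $2$-free finite parts of $E$
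of size $n$ have $o(n^{4/3})$ elements.
\end{enumerate}
\end{bigtheorem}

For $E\sub (M^d)^r$, let $R_E(n)$ be the least $N$ such that every sequence of $N$
points of $M^d$ has a subsequence of length $n$ whose increasing $r$-tuples are
either all in $E$ or all outside $E$.

\begin{bigtheorem}\label{ramsey}
Let $\CM$ be o-minimal, and let $E$ range over its definable relations.
\begin{enumerate}
\item If $\CM$ defines no group-interval, then every $R_E$ is bounded by a
polynomial.
\item If $\CM$ defines a group-interval but no infinite field, then every $R_E$ is
at most $2^{n^{O(1)}}$, and some $R_E$ is at least $2^{n-2}$.
\item If $\CM$ defines an infinite field, then for every $h$ some $R_E$ eventually
exceeds the $h$-times iterated exponential.
\end{enumerate}
\end{bigtheorem}

The new assertion in Theorem \ref{ramsey} is the upper bound in (2). The
combinatorial estimates behind both theorems are quoted from \cite{BCSTT},
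\cite{CFPSS} and \cite{JT}; our contribution is Theorem \ref{main}.

\subsection{Short and long intervals}

Our method comes from the work of Eleftheriou, Peterzil and Ramakrishnan on
interpretable groups, \cite{EPR}. They call an interval short if it is a finite
union of points and group-intervals. Following \cite{El}, they build a pre-geometry
from this notion, and they prove that no definable function on a product of two long
intervals is continuous and strictly monotone in both variables. They use this to
show that a group has no long directions at all. A general definable set does have
long directions. We use the same theorem to show that these directions interact only
through unary functions, so that all the algebra takes place in short intervals
attached to them.

\subsection{}
Here is an outline of the proof of Theorem \ref{main}. Given a tuple $\bar a$, we
choose a basis $\bar u$ for it in the short closure. Every element of $\dcl(M\bar a)$
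is then at a short distance from a point $w$ which depends on a single coordinate.
Its displacement from $w$ is a vector in an ordered vector space $V_w$. If there is
no field, this vector is obtained from displacements of single coordinates by sums
and by partial homomorphisms $V_w\to V_{w'}$.

The difficulty is that the spaces $V_w$ vary with $w$, and the homomorphisms vary
with the pair $(w,w')$. We regard the $V_w$ as a bundle with a flat connection, and
show that the homomorphisms respect the connections. Since the base of the bundle is
a linear order, all its fibers can be amalgamated, non-definably, into one ordered
vector space. In that space the variables separate.

\medskip
\noindent{\bf On the structure of the paper:} Section 2 collects what we need from
\cite{EPR} and \cite{PS}. Section 3 treats definable maps between group-intervals.
Bundles are introduced in Section 4 and constructed in Section 5. Theorem \ref{main}
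is proved in Section 6, and Theorems \ref{zar} and \ref{ramsey} in Section 7.

\section{Model theoretic preliminaries}

Fix an o-minimal $\CM$ and a sufficiently saturated and homogeneous elementary
extension $\MM$, in which $M$ is small. Until Section 7, ``definable'' means
definable in $\MM$ with parameters, and parameter sets are small. We use \cite{vdd}
freely. By uniform finiteness, $\MM$ defines an infinite field if and only if $\CM$
does.

A \emph{group-interval} will mean a generalized group-interval in the sense of
\cite[Definition 3.1]{EPR}: an interval with a definable partial addition which
makes it look like $(0,a)$, $(-a,0)$ or $(-a,a)$ in an ordered abelian group, with
$a=\infty$ allowed. An interval is \emph{short} if it is a finite union of points
and group-intervals, and \emph{long} otherwise. Two points are \emph{at a short
distance} if the closed interval between them is short. The set $\shcl(A)$ consists
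of the points at a short distance from an element of $\dcl(A)$.

\begin{fact}[\cite{EPR}]\label{epr}\leavevmode
\begin{enumerate}
\item The operator $\shcl$ is a pre-geometry, and every element of $\shcl(A)$ lies
in an $A$-definable short interval (Lemma 5.3 and Fact 5.2).
\item The union of a definable family of short intervals with a common point is
short (Theorem 4.6).
\item If $\bar u$ is $\shcl$-independent over $A$, then there are open intervals
$I_j\ni u_j$ such that every point of $\prod_j I_j$ realizes $\tp(\bar u/A)$, and
$u_j$ cuts $I_j$ into two long intervals (Fact 5.13).
\item If a definable $F:I\times J\to\MM$ is continuous and strictly monotone in each
variable, then $I$ or $J$ is short (Theorem 2).
\end{enumerate}
\end{fact}

We call a point \emph{long} if it is not in $\shcl(M)$. Part (1) of the next lemma
is a version, for types, of a step in the proof of \cite[Corollary 6.10]{EPR}.

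\begin{lemma}\label{long}
Let $\bar u$ be $\shcl$-independent over $M$.
\begin{enumerate}
\item Every $c\in\dcl(M\bar u)\setminus M$ is interdefinable over $M$ with some
$u_j$. In particular, $c$ is long.
\item If $v,v'\in\dcl(M\bar u)$ are at a short distance, then $v'\in\dcl(Mv)$.
\item If $v$ is long, then every short interval containing $v$ has two endpoints in
$\MM$, and all points of its closure realize $\tp(v/M)$.
\end{enumerate}
\end{lemma}

\proof (1) Write $c=F(\bar u)$, with $F$ definable over $M$. Near $\bar u$, the
function $F$ is continuous, and is constant or strictly monotone in each variable.
It behaves in the same way near every point of the box from Fact \ref{epr}(3), and
hence on the whole box. By Fact \ref{epr}(4), it depends there on at most one
variable, say the $j$-th. Choose $\bar u'$ in the box, with $u'_j=u_j$ and the other
coordinates generic over $M\bar u$. Then
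$c\in\dcl(M\bar u)\cap\dcl(M\bar u')=\dcl(Mu_j)$, and we finish by Exchange.

(2) If $v\in M$ then $v'$ is not long, so $v'\in M$. Otherwise $v$ and $v'$ are
interdefinable over $M$ with some $u_i$ and $u_j$. Then $u_j\in\shcl(Mu_i)$, so
$i=j$.

(3) A short interval containing $v$ cannot reach either end of the interval given by
Fact \ref{epr}(3). \qed

\medskip
We use the Trichotomy Theorem in the following form, known as weak local modularity;
see \cite{PS}, \cite{BV} and \cite[Section 5]{BCSTT}. Independence here refers to
$\dcl$.

\begin{fact}\label{wlm}
Assume that $\CM$ defines no infinite field. For all $X,Y\sub\MM$ there is
$Z\sub\MM$, independent from $XY$ over $\emptyset$, such that $X$ and $Y$ are
independent over $\dcl(XZ)\cap\dcl(YZ)$.
\end{fact}

\begin{fact}\label{imag}
If $X$ and $Y$ are independent over $A$, then an imaginary element which is
definable over $AX$ and over $AY$ is definable over $A$.
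\end{fact}

Indeed, by the dimension formula \cite[Fact 7.3]{EPR}, such an element has dimension
$0$ over $A$. It is therefore algebraic over $A$, and hence definable; see
\cite[Section 7.2]{EPR}.

\medskip
\emph{In Sections 3--6 we assume that $\CM$ defines no infinite field.}

\section{Charts}

It is convenient to forget the origin of a group-interval.

\begin{defn}
A \emph{chart} is an infinite interval $C$ with a definable $4$-ary relation, such
that $C$ is isomorphic to a convex subset of an ordered $\QQ$-vector space with its
order and the relation $y_1+y_2=y_3+y_4$. A chart is \emph{closed} if it has the
form $[a,b]$. A map between charts is \emph{affine} if it preserves the $4$-ary
relation.
\end{defn}

Every group-interval is a chart, as is every infinite subinterval of a chart. A
closed chart is the same thing as the closure of a bounded group-interval of the
form $(0,a)$. So closed charts are short, and being a closed chart is a first-order
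property of the defining parameters.

Let $\Delta(C)=\{y-y':y,y'\in C\}$. This is an interpretable set, and it is convex
in the ordered vector space $V(C)$ which it spans. If $J\sub C$ is a subinterval,
then $V(J)$ is a convex subspace of $V(C)$. We call a map into $V(C)$
\emph{definable} if, after division by some positive integer, it is a definable map
into $\Delta(C)$. We often use the fact that a definable, locally constant map on an
interval is constant.

A \emph{partial homomorphism} from $C$ to $C'$ is a definable, weakly monotone map
$\lambda:S\to\Delta(C')$, where $S\neq\{0\}$ is a convex symmetric subset of
$\Delta(C)$, and $\lambda(s+t)=\lambda(s)+\lambda(t)$ whenever $s,t,s+t\in S$. It
extends uniquely to a linear map on the span of $S$. Two partial homomorphisms with
the same germ at $0$ agree on their common domain, because their difference is
locally constant. A definable affine map $f$ has a \emph{linear part}
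$y-y'\mapsto f(y)-f(y')$, which is a partial homomorphism.

The next lemma adapts the analysis of \cite{LP} to a pair of charts.

\begin{lemma}\label{affine}
Let $C$ and $C'$ be $A$-definable charts, and let $J\sub C$ be an interval.
\begin{enumerate}
\item If $J$ is open and a definable $f:J\to C'$ is affine near each point, then $f$
is affine.
\item If $f:J\to C'$ is definable over $B\supseteq A$, and $a\in J\setminus\dcl(B)$,
then $f$ is affine on a $B$-definable open interval containing $a$.
\item Every partial homomorphism from $C$ to $C'$ has an $A$-definable germ at $0$,
and extends to an $A$-definable partial homomorphism.
\end{enumerate}
\end{lemma}

\proof For $x$ in the interior of $J$, let $\delta_x$ be the germ at $0$ of
$t\mapsto f(x+t)-f(x)$. Suppose that $\delta_x$ is constant on an open interval.
Then, for $x,x'$ in that interval, $t\mapsto f(x+t)-f(x'+t)$ is locally constant,
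and hence constant. So $f$ is affine there. This proves (1).

For (2) it suffices to show that $\delta_a$ is $A$-definable, since then the
$B$-definable set $\{x:\delta_x=\delta_a\}$ contains $a$. We may assume that $f$ is
not constant near $a$, so that $f(a)$ is in the interior of $C'$. Choose
$p,p^*\in C$ close to each other and $q,q^*\in C'$ close to each other, with
$\dim(pp^*qq^*/Ba)=4$. Put $B^*=Bpp^*qq^*$ and
$$a^*=a+(p^*-p),\qquad b^*=f(a)+(q^*-q),\qquad f^*(x)=f(x-(p^*-p))+(q^*-q).$$
Then $f^*$ is $B^*$-definable, $f^*(a^*)=b^*$, $a^*\notin\dcl(B^*)$ and
$\dim(a^*b^*/Ba)=2$.

Apply Fact \ref{wlm} to $X=Aa^*b^*$ and $Y=B^*$, and let
$H=\dcl(XZ)\cap\dcl(B^*Z)$. We have $\dim(a^*b^*/H)=\dim(a^*b^*/B^*Z)=1$ and
$a^*\notin H$. So $b^*=g(a^*)$ for an $H$-definable function $g$. Since $a^*$ is
generic over $B^*Z$, the functions $f^*$ and $g$ agree near $a^*$. Thus $\delta_a$
is definable over $Aa^*b^*Z$. It is also definable over $Ba$, which is independent
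from $a^*b^*Z$ over $A$. Fact \ref{imag} now applies.

(3) A partial homomorphism $\lambda$ agrees near $0$ with the linear part of an
affine map $y\mapsto y_0'+\lambda(y-y_0)$, defined on a suitable interval. Its germ
is therefore $A$-definable, by the proof of (2). Take an $A$-definable family which
contains $\lambda$, and keep those members which are partial homomorphisms with this
germ. Their domains are nested, and their union is the required extension. \qed

\begin{lemma}\label{choice}
Let $C$ be a $B$-definable chart which contains two points of $\dcl(B)$. Then every
$B$-definable open interval $J\sub C$ contains a point of $\dcl(B)$.
\end{lemma}

\proof Let $p<q$ be the two points. If $J$ has no endpoint in $C$, then $J=C$.
Otherwise, assume by symmetry that its left endpoint $\alpha$ is in $C$. The set of
$y\in(p,q)$ with $\alpha+(y-p)\in J$ is an interval $(p,y_0)$, and we take
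$\alpha+\frac12(y_0-p)$. \qed

\section{Bundles of charts}

\subsection{Definitions}

\begin{defn}
A \emph{bundle} over an open interval $U$ is a definable family $\bC$ of closed
charts $C_v=[v,r(v)]$, $v\in U$, such that:
\begin{enumerate}[(i)]
\item $r$ is continuous and strictly increasing, and the midpoint of $C_v$ depends
continuously on $v$;
\item any two of the charts induce the same relation on their intersection.
\end{enumerate}
We also regard a single chart $C_w$, with a chosen point $w\in C_w$, as a bundle
over $U=\{w\}$. We write $V_v$ for $V(C_v)$.
\end{defn}

If $z$ is close to $v$ then, by (i), $C_v\cap C_z$ contains at least half of each of
the two charts. So $V(C_v\cap C_z)$ is all of $V_v$ and all of $V_z$, and we obtain
an isomorphism of ordered vector spaces $\tau_{vz}:V_v\to V_z$.

\begin{defn}
A \emph{section} over an interval (possibly a point) $W\sub U$ is a definable map
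$\sigma$ with $\sigma(v)\in V_v$ for $v\in W$. It is \emph{flat} if
$\sigma(z)=\tau_{vz}\sigma(v)$ for every $v\in W$ and all $z\in W$ close to $v$.

A \emph{flat functional} with values in a $\QQ$-vector space $G$ is a family of
linear maps $\iota_v:V_v\to G$, $v\in U$, such that $\iota_v(\sigma(v))$ is
independent of $v\in W$ for every flat section $\sigma$ over every $W$.
\end{defn}

Sections may be defined over any parameters. Functionals need not be definable.

The flat sections over $W$ form a vector space, and each of them has constant sign.
Hence, for $v<v'$, the pairs $(\sigma(v),\sigma(v'))$, with $\sigma$ flat over
$[v,v']$, form the graph of an order-preserving linear bijection $T_{vv'}$ from a
subspace of $V_v$ onto a subspace of $V_{v'}$. The following remark is used twice.
Given $v_1<\cdots<v_k$, all the flatness conditions which involve only these points
follow from
\begin{equation}\label{consec}
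\iota_{v_{i+1}}\circ T_{v_iv_{i+1}}=\iota_{v_i}
\quad\text{on the domain of }T_{v_iv_{i+1}},\qquad 1\leq i<k.
\end{equation}

\subsection{Constructing flat functionals}

\begin{lemma}\label{order}
Every bundle has a flat functional which consists of order embeddings into an
ordered $\QQ$-vector space.
\end{lemma}

\proof By the compactness theorem, it is enough to embed finitely many fibers
$V_{v_1},\ldots,V_{v_k}$ so that (\ref{consec}) holds. Ordered $\QQ$-vector spaces
have the amalgamation property. So we may amalgamate the fibers one after another,
along the maps $T_{v_iv_{i+1}}$. \qed

\medskip
In the next two proofs we use the fact that a system of $\QQ$-linear equations, with
unknowns and constants in a vector space $G$, is solvable as soon as each finite
subsystem is.

\begin{lemma}\label{integrate}
Let $\iota$ be a flat functional on a bundle over an open interval $U$. There is
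$\phi:U\to G$ such that $\phi(y)-\phi(v)=\iota_v(y-v)$ for all $v\in U$ and
$y\in U\cap C_v$.
\end{lemma}

\proof It suffices to define $\phi$ on finitely many points $v_1<\cdots<v_k$. Choose
its values successively, so that
$\phi(v_{l+1})-\phi(v_l)=\iota_{v_l}(v_{l+1}-v_l)$ whenever $v_{l+1}\in C_{v_l}$.

Suppose that $v_j\in C_{v_i}$ and $i\leq l<j$. For $z\in[v_i,v_l]$, both $v_l$ and
$v_{l+1}$ lie in $C_z$, and their difference defines a flat section over
$[v_i,v_l]$. Hence $\iota_{v_i}(v_{l+1}-v_l)=\iota_{v_l}(v_{l+1}-v_l)$. Summing over
$l$ gives $\iota_{v_i}(v_j-v_i)=\phi(v_j)-\phi(v_i)$. \qed

\medskip
Call a section $\rho$ \emph{increasing at $v$} if $\rho(z)\geq\tau_{vz}\rho(v)$ for
$z>v$ close to $v$, and $\rho(z)\leq\tau_{vz}\rho(v)$ for $z<v$ close to $v$. Define
\emph{decreasing at $v$} similarly. We say that $\rho$ is \emph{monotone} if it is
increasing at every point or decreasing at every point.

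\begin{lemma}\label{extend}
Let $\rho$ be a positive monotone section over $U$, and let $J_v$ be the span of
$[-\rho(v),\rho(v)]$ in $V_v$. Let $\ell_v:J_v\to G$ be linear maps such that
$\ell_v(\sigma(v))$ is independent of $v$ for every flat section $\sigma$ satisfying
$|\sigma|\leq\rho$ on its domain. Then the $\ell_v$ extend to a flat functional.
\end{lemma}

\proof Assume that $\rho$ is increasing; the other case is symmetric. If $\sigma$ is
flat over $[v,v']$, then the signs of $\rho-\sigma$ and $\rho+\sigma$ are definable
functions which are weakly increasing at each point. They are therefore weakly
increasing on $[v,v']$. So $|\sigma(v)|\leq\rho(v)$ implies $|\sigma|\leq\rho$ on
$[v,v']$. After dividing by an integer, we conclude that if $t\in J_v$ is in the
domain of $T_{vv'}$, then $T_{vv'}t\in J_{v'}$ and $\ell_{v'}(T_{vv'}t)=\ell_v(t)$.

It suffices to treat finitely many points $v_1<\cdots<v_k$, and we do so from right
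to left. Let $\iota_{v_k}$ be any linear extension of $\ell_{v_k}$. Suppose that
$\iota_{v_{i+1}}$ has been defined. By the previous paragraph, the maps $\ell_{v_i}$
and $\iota_{v_{i+1}}\circ T_{v_iv_{i+1}}$ agree on the intersection of their
domains. Let $\iota_{v_i}$ be a common linear extension. Then (\ref{consec})
holds. \qed

\section{Bundles at long points}

\begin{defn}
A \emph{pointed bundle} is a pair $(\bC,w)$, where $\bC$ is an $M$-definable bundle
over $U\ni w$, and one of the following holds:
\begin{enumerate}[(a)]
\item $U=\{w\}\sub M$ and $C_w$ is a group-interval;
\item $U$ is an open interval and $w$ is long.
\end{enumerate}
\end{defn}

In both cases $C_w$ is short, is definable over $Mw$, and contains two points of
$\dcl(Mw)$.

\begin{prop}\label{exist}
Let $\bar u$ be $\shcl$-independent over $M$, and let
$c\in\shcl(M\bar u)\setminus\dcl(M\bar u)$. Then there is a pointed bundle $(\bC,w)$
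with $w\in\dcl(M\bar u)$ and $c\in C_w$.
\end{prop}

\proof Take $b\in\dcl(M\bar u)$ at a short distance from $c$. If $b\in M$, then $c$
lies in an $M$-definable short interval. As $\CM\prec\MM$, its decomposition into
points and group-intervals can be chosen over $M$. This gives a pointed bundle of
type (a).

Assume now that $b\notin M$, so that $b$ is long. Let $P$ be the set of realizations
of $\tp(b/M)$. By Fact \ref{epr}(1) and Lemma \ref{long}(3), there is
$\alpha\in P\cap\dcl(Mb)$ such that $\alpha<c$ and $[\alpha,c]$ is short and
contained in $P$.

\smallskip
\emph{Step 1: A canonical local structure on $P$.} Call an open chart $K\ni v$ a
\emph{reference chart at $v$} if it is defined over $Me$, for a finite tuple $e$
with $v\notin\dcl(Me)$. The set $P$ contains a group-interval, which is a reference
chart at its generic points. So, by homogeneity, there is a reference chart at every
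$v\in P$.

Any two reference charts at $v$, defined over $Me_1$ and $Me_2$, agree near $v$. To
see this, choose a conjugate $e_3$ of $e_1$ over $Mv$, independent from $e_1e_2$
over $Mv$. Then $v\notin\dcl(Me_ie_3)$ for $i=1,2$. By Lemma \ref{affine}(2),
applied to the identity map, both charts agree near $v$ with the chart given by
$e_3$.

Say that an open chart is \emph{true at $v$} if it agrees near $v$ with the
reference charts at $v$. Given an $M$-definable family of charts, the set of
parameters of those members which are true at $v$ is definable and invariant over
$Mv$. It is therefore defined by a formula $\theta(v,e)$ over $M$, and the same
formula works for all $v\in P$.

An open chart contained in $P$ is true at each point which is generic over its
parameters. Hence it is true at all but finitely many points. Call it \emph{true} if
it is true at all of its points. By Lemma \ref{affine}(1), two true charts agree on
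their intersection.

\smallskip
\emph{Step 2: Stretching the charts.} We can cover $[\alpha,c]$ by finitely many
true charts $K_1,\ldots,K_k$, each the interior of a closed chart. Indeed, the
group-intervals which make up $[\alpha,c]$ are true away from finitely many points.
Around these points, and around the finitely many points which the group-intervals
miss, we use small pieces of reference charts.

Fix an $M$-definable family of interiors of closed charts which includes
$K_1,\ldots,K_k$. For $v\in P$, let $r(v)$ be the supremum of the union of the true
members of the family which contain $v$. Such members exist, because $v$ is
conjugate to $\alpha$. They are short and lie in $P$, so $r$ is the restriction of
an $M$-definable function, by Step 1. By Fact \ref{epr}(2) and Lemma \ref{long}(3),
we have $r(v)\in P$.

Clearly $r(v)>v$, and $r$ is weakly increasing on $P$. It is not constant, since
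$P\cap M=\emptyset$. As $P$ is a complete type, $r$ is continuous and strictly
increasing there.

The true charts containing $v$ together make $[v,r(v))$ a chart, and any two of
these new charts agree on their intersection. If $v<v'<r(v)$, then $r(v)$ is an
interior point of $[v',r(v'))$. So $r(v)=2y-y'$ in that chart, for some
$y,y'\in(v',r(v))$. Thus the chart $[v,r(v))$ has a supremum in its ambient vector
space. Taking the closure of its $4$-ary relation, we obtain a closed chart
$C_v=[v,r(v)]$.

The charts $C_v$ are uniformly $M$-definable and agree on their intersections. Their
midpoints are continuous on $P$. By compactness they form a bundle over some
$M$-definable open interval $U\supseteq P$.

Finally, if $r^i(\alpha)\in K_l$ then $r^{i+1}(\alpha)\geq\sup K_l$. So the sequence
$\alpha,r(\alpha),r^2(\alpha),\ldots$ passes $c$ after at most $k$ steps. We let $w$
be its last term which is at most $c$. \qed

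\section{Separating the variables, and the main theorem}

\subsection{Additive vectors}

Fix $\bar a\in\MM^n$, with $n\geq 1$. Reorder its coordinates so that
$\bar u=(a_1,\ldots,a_m)$ is a maximal $\shcl$-independent subtuple over $M$. An
element $c$ which is definable over $M\bar a$ is the value at $\bar a$ of an
$M$-definable function, which we denote by $c(\bar x)$. Any two such functions agree
on an $M$-definable set containing $\bar a$.

Call $c\in\MM$ \emph{basic} if $c\in\dcl(Ma_i)$ for some $i$. In that case we take
$c(\bar x)$ to depend on one variable only. By Lemma \ref{long}(1), all elements of
$\dcl(M\bar u)$ are basic. \emph{In this subsection, all pointed bundles $(\bC,w)$
have $w\in\dcl(M\bar u)$.}

\begin{defn}
Let $(\bC,w)$ be a pointed bundle over $U$, and let $s\in V_w$ be definable over
$M\bar a$. We say that $s$ is \emph{additive} if the following holds for every
$M$-definable open interval $U_0$ with $w\in U_0\sub U$ (for $U_0=U$, in case (a)).

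There is an $M$-definable set $D\ni\bar a$, on which $w(\bar x)\in U_0$ and
$s(\bar x)\in V_{w(\bar x)}$, such that for every flat functional $\iota$ over
$U_0$, with values in any $G$, there are $f_1,\ldots,f_n:\MM\to G$ with
$$\iota_{w(\bar x)}(s(\bar x))=f_1(x_1)+\cdots+f_n(x_n)
\qquad\text{for all }\bar x\in D.$$
\end{defn}

The additive vectors clearly form a subspace of $V_w$.

\begin{lemma}\label{leaf}
If $y\in C_w$ is basic, then $y-w$ is additive.
\end{lemma}

\proof In case (a), $\iota_w(y(\bar x)-w)$ depends on one variable. In case (b), we
have $y\in U_0$ by Lemma \ref{long}(3). Choose $D$ on which $w(\bar x)\in U_0$ and
$y(\bar x)\in U_0\cap C_{w(\bar x)}$. By Lemma \ref{integrate}, the function in
question is $\phi(y(\bar x))-\phi(w(\bar x))$. \qed

\medskip
The following is our main lemma.

\begin{lemma}\label{transport}
Let $(\bC,w)$ and $(\bC',w')$ be pointed bundles, and let $\lambda$ be an
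$Mww'$-definable partial homomorphism from $C_w$ to $C'_{w'}$. If $s$ is additive
and lies in the domain of $\lambda$, then $\lambda(s)$ is additive.
\end{lemma}

\proof We first arrange that the domain $S$ of $\lambda$ depends on $w$ alone. The
interval $Y=\{y\in C_w:y-w\in S\}$ is definable over $M\bar u$. Its endpoints in
$C_w$ are at a short distance from $w$. So $Y$ is $Mw$-definable, by Lemma
\ref{long}(2).

If $w\in M$, we restrict $\lambda$ to $\{\pm(y-w):y\in Y\}$. If $w$ is long, we put
$\rho=\frac12(\sup Y-w)$ and restrict $\lambda$ to $[-\rho,\rho]$. In both cases the
new domain contains $s/2$, and we may replace $s$ by $s/2$. Now write
$\lambda=\lambda_{ww'}$, $S=S(w)$ and $\rho=\rho(w)$, as members of $M$-definable
families.

Let $U'_0\ni w'$ be given, as in the definition of additivity for $(\bC',w')$.

\begin{claim*}
There is an $M$-definable cell $E\sub U\times U_0'$ containing $(w,w')$, with
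projection $U_1\sub U$, such that:
\begin{enumerate}[(i)]
\item For $(v,v')\in E$, the map $\lambda_{vv'}$ is a partial homomorphism from
$C_v$ to $C'_{v'}$ with domain $S(v)$.
\item For $(v,v')\in E$ and all $(z,z')\in E$ close to it, the maps
$\tau'_{v'z'}\circ\lambda_{vv'}$ and $\lambda_{zz'}\circ\tau_{vz}$ agree wherever
both are defined.
\item If $w$ is long, then $\rho$ is a positive monotone section over $U_1$.
\item The cell $E$ is open, or is the graph of a continuous strictly monotone
function, or has a one-point projection to one of the axes. Its horizontal and
vertical fibers are convex.
\end{enumerate}
\end{claim*}

\begin{proof}[Proof of Claim]
Start with a cell in which $(w,w')$ is generic over $M$ and on which (i) holds. It
is enough to verify (ii) at $(w,w')$, and to show that $\rho$ is increasing or
decreasing at $w$. These are first-order conditions, so they will then hold on a
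smaller cell. We obtain (iv) by choosing the functions which define that cell to be
constant or strictly monotone.

If $w$ is long, choose $w_0<w$ close to $w$ and generic over $Mww'$. If $w\in M$,
put $w_0=w$. Choose $w_0'$ in the same way, generic over $Mww'w_0$ when $w'$ is
long. Then $(w,w')$ is still generic in the cell over $Mw_0w_0'$.

For $z$ near $w$, identify $V_z$ with $V_{w_0}$ by means of $\tau_{w_0z}$. The
intersection $C_{w_0}\cap C_w\cap C_z$ spans all three spaces, so $\tau_{wz}$
becomes the identity. Do the same for $\bC'$. Each $\lambda_{zz'}$ now has the germ
of a partial homomorphism from $C_{w_0}$ to $C'_{w_0'}$.

By Lemma \ref{affine}(3), the germ of $\lambda_{ww'}$ is definable over $Mw_0w_0'$.
By genericity, $\lambda_{zz'}$ has that same germ for all $(z,z')$ in the cell which
are close to $(w,w')$. Hence $\lambda_{zz'}$ and $\lambda_{ww'}$ agree on their
common domain, which is (ii) at $(w,w')$.

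Similarly, when $w$ is long, $z\mapsto\rho(z)$ has become an $Mw_0$-definable
function into $V_{w_0}$. It is therefore weakly monotone near the generic point $w$.
\end{proof}

Let $\iota'$ be a flat functional on $\bC'$ over $U_0'$. We pull it back to $\bC$.

Let $\sigma$ be a flat section over $W\sub U_1$, with $\sigma(v)\in S(v)$ for all
$v\in W$. Put $E_W=E\cap(W\times U_0')$. This set is definably connected, so its
projection $W'$ to $U_0'$ is convex. Fix $v'\in W'$. By (ii), the function
$v\mapsto\lambda_{vv'}(\sigma(v))$ is locally constant on the convex set
$\{v:(v,v')\in E_W\}$. So it has a single value, which we call $\sigma'(v')$.

By (iv), if $(v,v')\in E_W$ then for every $z'\in W'$ close to $v'$ there is $z$
close to $v$ with $(z,z')\in E_W$. Therefore (ii) shows that $\sigma'$ is a flat
section over $W'$. It follows that
\begin{equation}\label{const}
\iota'_{v'}\bigl(\lambda_{vv'}(\sigma(v))\bigr)\quad\text{is constant on }E_W.
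\end{equation}

Taking $W$ to be a point, we see that $\ell_v=\iota'_{v'}\circ\lambda_{vv'}$ does
not depend on the choice of $v'$ with $(v,v')\in E$. Extend $\ell_v$ linearly to the
span of $S(v)$. If $w$ is long then, by (iii), (\ref{const}) and Lemma \ref{extend},
the $\ell_v$ extend to a flat functional $\iota$ over $U_1$. If $w\in M$, let
$\iota_w$ be any linear extension of $\ell_w$.

Now take the set $D$ given by the additivity of $s$ for $U_1$. Shrink it so that
$(w(\bar x),w'(\bar x))\in E$ and $s(\bar x)\in S(w(\bar x))$ on $D$. This set does
not depend on $\iota'$, and on it we have
$$\iota'_{w'(\bar x)}\bigl(\lambda_{w(\bar x)w'(\bar x)}(s(\bar x))\bigr)
=\iota_{w(\bar x)}(s(\bar x)).$$
The right-hand side is a sum of functions of single variables. \qed

\begin{prop}\label{additive}
If $(\bC,w)$ is a pointed bundle and $c\in C_w\cap\dcl(M\bar a)$, then $c-w$ is
additive.
\end{prop}

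\proof Put $B_i=\dcl(Ma_1\ldots a_i)$, for $m\leq i\leq n$. We prove the statement
for $c\in B_i$, for all pointed bundles at once, by induction on $i$. If $c\in B_m$
then $c$ is basic, and Lemma \ref{leaf} applies.

Let $c\in B_i\setminus B_{i-1}$. Then $a_i\notin B_{i-1}$, while
$a_i\in\shcl(M\bar u)$. By Proposition \ref{exist}, we have $a_i\in C'_{w'}$ for
some pointed bundle $(\bC',w')$.

Write $c=f(a_i)$, with $f$ definable over $B_{i-1}$. By Lemma \ref{affine}(2), there
is a $B_{i-1}$-definable open interval $J$, with $a_i\in J\sub C'_{w'}$, on which
$f$ is an affine map into $C_w$. By Lemma \ref{affine}(3), its linear part extends
to an $Mww'$-definable partial homomorphism $\lambda$. By Lemma \ref{choice}, there
is $\alpha\in J\cap B_{i-1}$. Now
$$c-w=(f(\alpha)-w)+\lambda\bigl((a_i-w')-(\alpha-w')\bigr).$$
The vectors $f(\alpha)-w$ and $\alpha-w'$ are additive by induction, and $a_i-w'$ is
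additive by Lemma \ref{leaf}. We finish by Lemma \ref{transport}. \qed

\subsection{Proof of Theorem \ref{main}}

We show, by induction on $n$, that every $M$-definable subset of $\MM^n$ is
semilinear. The theorem follows by restricting the functions to $M$.

Every subset of $\MM$ is semilinear. So is every condition $g(x_i)<g'(x_j)$, for
unary functions $g,g'$ into $\MM$, because the order $(\MM,<)$ embeds into an
ordered $\QQ$-vector space.

Assume the result for $n$. By cell decomposition, it suffices to treat the sets
$\{(\bar x,y):\bar x\in X,\ y<F(\bar x)\}$, where $F:X\to\MM$ is $M$-definable and
$X\sub\MM^n$, and the similar sets with $y>F(\bar x)$. We consider the first kind.
By compactness, it is enough to find, for each $\bar a\in X$, an $M$-definable set
$D\ni\bar a$ on which the condition $y<F(\bar x)$ agrees with a semilinear one. The
set $D$ itself is semilinear by induction.

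Choose $\bar u$ as above and put $c=F(\bar a)$. If $c\in\dcl(M\bar u)$ then $c$ is
basic. So $F(\bar x)=g(x_j)$ on some such $D$, and we are done.

Otherwise $c\in\shcl(M\bar u)\setminus\dcl(M\bar u)$, and Proposition \ref{exist}
gives a pointed bundle $(\bC,w)$ over $U$, with $c\in C_w$. Let $\iota$ be a flat
functional consisting of order embeddings, as in Lemma \ref{order}. By Proposition
\ref{additive}, there are $D\ni\bar a$ and $f_1,\ldots,f_n$ such that, on $D$,
$$F(\bar x)\in C_{w(\bar x)}\quad\text{and}\quad
\iota_{w(\bar x)}\bigl(F(\bar x)-w(\bar x)\bigr)=f_1(x_1)+\cdots+f_n(x_n).$$
If $w$ is long, shrink $D$ so that $C_{w(\bar x)}\sub U$ on $D$, using Lemma
\ref{long}(3), and take $\phi$ from Lemma \ref{integrate}. If $w\in M$, put
$\phi(y)=\iota_w(y-w)$ for $y\in C_w$. Extend $\phi$ arbitrarily to $\MM$.

For $\bar x\in D$, we have $y<F(\bar x)$ if and only if either $y$ lies below
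$C_{w(\bar x)}$, or else $y\in C_{w(\bar x)}$ and
$$f_1(x_1)+\cdots+f_n(x_n)+\phi(w(\bar x))-\phi(y)>0.$$
Since $w(\bar x)$ depends on one variable, the last condition is a separated
inequality. The other two conditions compare $y$ with unary functions of that
variable. This ends the proof of Theorem \ref{main}. \qed

\medskip
\noindent{\bf Note.} If there are no group-intervals then $\shcl=\dcl$, and only the
first case of the proof occurs. Every definable set is then a Boolean combination of
unary conditions and conditions $g(x_i)<g'(x_j)$. This recovers the result of
\cite{MRS} mentioned in the introduction.

\section{Zarankiewicz's problem and Ramsey functions}

We drop the assumption that $\CM$ defines no field.

\subsection{Finite configurations}

\begin{lemma}\label{finite}
Let $E\sub M^{d_1}\times\cdots\times M^{d_r}$ be semilinear. There are $d$ and a set
$E^*\sub(\mathbb R^d)^r$, defined by a Boolean combination of linear inequalities,
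with the following property. For every finite $X_1,\ldots,X_r$, with
$X_l\sub M^{d_l}$, there are injections $e_l:X_l\to\mathbb R^d$ such that
$$(b_1,\ldots,b_r)\in E\iff(e_1(b_1),\ldots,e_r(b_r))\in E^*
\qquad(b_l\in X_l).$$
\end{lemma}

\proof Suppose that $E$ is defined by $s$ separated inequalities. Group their
summands by blocks, so that the $i$-th inequality reads
$h_{i1}(b_1)+\cdots+h_{ir}(b_r)>0$. On $X_1\times\cdots\times X_r$, the truth values
of this inequality amount to finitely many linear conditions, with integer
coefficients, on the finitely many elements $h_{il}(b)$. The theory of nontrivial
ordered $\QQ$-vector spaces is complete, so these conditions can also be satisfied
in $\mathbb R$. Let $e_l(b)$ consist of the $s$ resulting real numbers and one more
coordinate which makes $e_l$ injective. \qed

\begin{fact}\label{comb}
Let $E^*\sub(\mathbb R^d)^r$ be defined by a Boolean combination of linear
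inequalities.
\begin{enumerate}
\item \cite{BCSTT} The $k$-free finite parts of $E^*$ of size $n$ have
$O_{E^*,k,\varepsilon}(n^{r-1+\varepsilon})$ elements, for every $\varepsilon>0$.
\item \cite{JT} We have $R_{E^*}(n)\leq 2^{n^{O(1)}}$.
\item \cite{APPRS}, \cite{CFPSS} If $r=2$, then $R_{E^*}$ is bounded by a
polynomial.
\end{enumerate}
On the other hand, by \cite{CFPSS}, for every $h$ there is a semialgebraic relation
whose Ramsey function eventually exceeds the $h$-times iterated exponential.
\end{fact}

We also recall the standard examples for point-line incidence.

\begin{fact}\label{lines}
Over every infinite field $K$, the relation $y=ax+b$ between points $(x,y)$ and
lines $(a,b)$ has arbitrarily large $2$-free finite parts, of size $n$ and with at
least $n^{4/3}/5$ elements.
\end{fact}

\proof The whole relation is $2$-free. In characteristic $0$, let $x,a$ range over
$\{1,\ldots,q\}$, let $b$ range over $\{1,\ldots,q^2\}$, and let $y$ range over
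$\{1,\ldots,2q^2\}$. This gives $n=3q^3$ and $q^4$ incidences. If $K$ contains
$\mathbb F_p[t]$, use polynomials of degree less than $e$ for $x,a$ and of degree
less than $2e$ for $y,b$. Otherwise $K$ has arbitrarily large finite subfields, and
we use all points and lines over these. \qed

\subsection{Proof of Theorem \ref{zar}}
The implication (1)$\Rightarrow$(2) is Theorem \ref{main}. Lemma \ref{finite} and
Fact \ref{comb}(1) give (2)$\Rightarrow$(3). The implication (3)$\Rightarrow$(4) is
immediate, and (4)$\Rightarrow$(1) follows from Fact \ref{lines}. \qed

\subsection{Proof of Theorem \ref{ramsey}}
(1) By the Note in Section 6, membership of an increasing $r$-tuple in $E$ is
determined by finitely many semilinear relations, each involving at most two of its
terms. Apply Lemma \ref{finite} and Fact \ref{comb}(3) to these relations in turn.

(2) Given a finite sequence, apply Lemma \ref{finite} with every $X_l$ equal to its
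set of terms, and send each term $b$ to $(e_1(b),\ldots,e_r(b))$. The upper bound
then follows from Theorem \ref{main} and Fact \ref{comb}(2).

For the lower bound we use a familiar example. Take an increasing arithmetic
progression of length $N$ in a chart, and the relation $z-y<y-x$. If it holds on all
increasing triples of a subsequence, then the distance to the last term is at least
halved at each step. If it fails on all of them, then the distance from the first
term at least doubles at each step. In either case, a subsequence of length $n$
requires $N>2^{n-2}$.

(3) The field is real closed or algebraically closed, and in either case $\CM$
defines a real closed field; see \cite{PS}. The finite examples from Fact \ref{comb}
transfer to it, by the completeness of the theory of real closed fields. \qed

\medskip
Recall that the \emph{Shelah expansion} of $\CM$ is obtained by naming all sets
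$X\cap M^n$, where $X$ is definable in $\MM$. By \cite{Sh}, it eliminates
quantifiers.

\begin{cor}
If an o-minimal structure defines no infinite field, then its Shelah expansion
interprets no infinite field.
\end{cor}

\proof Suppose that it interprets one. Choose representatives for the points and
lines over that field. Their incidence relation is the trace on $M$ of a relation
definable in $\MM$. By Fact \ref{lines}, this contradicts Theorem \ref{zar} for
$\MM$. \qed

\medskip
Walsberg, \cite{Wa}, has constructed a weakly o-minimal structure which interprets
no infinite group, while its Shelah expansion interprets an infinite field. So the
corollary, and with it Theorem \ref{main}, does not extend to weakly o-minimal
structures.

\end{document}
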